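\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\zz{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\fav}{Fav}

\begin{document}

\title{A short proof of the power law for the Favard length of product Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of {\L}aba and Zhai states that the $n$-th iteration of a one-dimensional
product Cantor set has Favard length $O(n^{-c})$ for some $c>0$, provided that some
projection of the set has positive length. We give a short self-contained proof.
It does not use the hypothesis on projections, so the power law holds for all such
product sets.
\end{abstract}


\section{Introduction}\label{intro}

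Let $A$ and $B$ be subsets of $\{0,1,\dots,K-1\}$, each with at least two elements,
such that $|A|\,|B|=K$. Define
$$
E_0=[0,1]^2,\qquad E_{n+1}=K^{-1}\big((A\times B)+E_n\big).
$$
Then $E_n$ is a union of $K^n$ squares of side $K^{-n}$, and these sets decrease to a
purely unrectifiable Cantor set $E_\infty$ of positive and finite length. Put
$\pi_\theta(x,y)=x\cos\theta+y\sin\theta$. By Besicovitch's projection theorem, the
{\em Favard length}
$$
\fav(E_n)=\int_0^\pi|\pi_\theta(E_n)|\,d\theta
$$
tends to $0$. The problem is to say how fast.

Mattila \cite{Mattila} showed that $\fav(E_n)\geq cn^{-1}$, and the first explicit upper
bound is due to Peres and Solomyak \cite{PS}. For the four-corner set ($K=4$,
$A=B=\{0,3\}$), Nazarov, Peres and Volberg \cite{NPV} obtained the power law
$\fav(E_n)\leq C_\epsilon n^{-1/6+\epsilon}$; Marshall \cite{Mar} has since replaced
$1/6$ by $1/5$. The main theorem of {\L}aba and Zhai \cite[Theorem 1.1]{LZ} asserts a
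power law whenever $|\pi_{\theta_0}(E_\infty)|>0$ for some $\theta_0$. Their argument
uses the tiling theory of Kenyon \cite{Ke} and Lagarias and Wang \cite{LW}.

Later work replaced this hypothesis by conditions on the polynomials $\sum_{a\in A}x^a$
and $\sum_{b\in B}x^b$. Bond, {\L}aba and Volberg \cite{BLV} treated $|A|,|B|\leq6$,
{\L}aba and Marshall \cite{LM} treated $|A|,|B|\leq10$, and further classes are covered
in \cite{LM}, \cite{Mar}. These results depend on the structure of vanishing sums of
roots of unity. They give a power law if all zeros on the unit circle are roots of
unity, and the bound $n^{-c/\log\log n}$ otherwise.

We prove the theorem of {\L}aba and Zhai with its hypothesis on $\theta_0$ removed.
As far as we know, the result is new in this generality.

\begin{theorem}\label{main-thm}
For all $K,A,B$ as above, there are $p\in(6,\infty)$ and $C>0$, depending only on
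$K,A,B$, such that
$$
\fav(E_n)\leq Cn^{-1/p}\qquad\text{for all }n\geq1.
$$
\end{theorem}

Our value of $p$ is very large. The comment after Theorem 1.1 in \cite{LZ} also gives a
numerical range of $p$ in terms of $\tan\theta_0$, and we do not recover that range.
Its derivation there rests on \cite[Lemma 5.1]{LZ}, to which we give a counterexample
in Section \ref{sec-range}.

We keep the two-part plan of \cite{NPV}: a long projection forces an $L^2$ bound at
many scales, and such a bound can hold only for few directions. Also from \cite{NPV}
are the use of Salem's positivity trick, the pigeonholing of frequency scales, and the
averaging of Riesz products over directions. The idea of applying Salem's trick on a
difference set $\Gamma-\Gamma$ that avoids the troublesome zeros is from \cite{BLV}.
Telescoping products appear in both papers. We reprove all that we need; the deepest
fact we quote is Plancherel's theorem. There are two new steps.

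The first replaces the combinatorial half of \cite{NPV}, on which \cite{LZ} and
\cite{BLV} rely and which is refined in \cite{Mar}. If $\pi_\theta(E_\infty)$ has
positive length, its self-similar pieces are essentially disjoint \cite{Ke}, so its
indicator function is fixed by a natural linear operator. We observe that the indicator
function of a suitable $\pi_\theta(E_k)$ is {\em almost} fixed. The $L^2$ bound then
follows from the triangle inequality, with no stopping times or maximal functions.
(The decrements $|\pi_\theta(E_k)|-|\pi_\theta(E_{k+1})|$ that control the error were
studied by Bongers \cite{Bon} in connection with lower bounds.)

The second replaces both the tiling theory and the number theory. If we group the digits
into blocks of length $j$, the base becomes $K^j$, while the number of points that
$\Gamma-\Gamma$ has to avoid grows only linearly in $j$. Already for $j=9$ there is so
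much room that a greedy colouring produces $\Gamma$, whatever the arithmetic nature of
the zeros.

Section \ref{sec-prel} contains the notation, the change of base and Salem's trick.
In Section \ref{sec-outline} we state the two halves of the argument and deduce the
theorem. They are proved in Sections \ref{sec-prop1} and \ref{sec-prop2}, except for the
construction of $\Gamma$, which is given in Section \ref{sec-colour}.
Section \ref{sec-range} is not needed for the proof.


\section{Preliminaries}\label{sec-prel}

All constants depend only on $K,A,B$. We write $e(x)=e^{-2\pi ix}$ and
$\widehat f(\xi)=\int f(x)e(x\xi)\,dx$, and $\|x\|$ is the distance from $x$ to $\zz$.
Let
$$
A_n=A+KA+\dots+K^{n-1}A,\qquad A_0=\{0\},
$$
define $B_n$ in the same way, and put $D_n=A_n\times B_n$. Then $|D_n|=K^n$ and
$E_n=K^{-n}(D_n+[0,1]^2)$. For a finite set $F\subset\zz$, let
$$
P_F(x)=\frac1{|F|}\sum_{a\in F}e(ax),\qquad\text{so that}\qquad
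P_{A_n}(x)=\prod_{k=0}^{n-1}P_A(K^kx).
$$

Consider the finite set
$$
Z=\{Kx:\ x\in\rr/\zz,\ P_A(x)P_B(x)=0\}\setminus\{0\}\ \subset\ \rr/\zz,
$$
and note that $Z=-Z$. We may assume that
\begin{equation}\label{e-base}
K\geq7\qquad\text{and}\qquad(4|Z|+1)^2\leq K/2.
\end{equation}
To see this, replace $(K,A,B)$ by $(K^9,A_9,B_9)$. This replaces $E_n$ by $E_{9n}$,
which is harmless because the sets $E_n$ decrease. If $P_{A_9}(x)P_{B_9}(x)=0$, then
$y=K^kx$ is a zero of $P_AP_B$ for some $0\leq k\leq8$, and $K^9x=K^{9-k}y$. There are at
most $2(K-1)$ such zeros $y$ modulo $1$, so the new set $Z$ has at most $18(K-1)$
elements. Finally, $(72K)^2\leq K^9/2$ since $K\geq4$. We assume (\ref{e-base}) until
the end of Section \ref{sec-colour}.

The next objects depend on $\theta$, which we usually omit from the notation. Let
$P(\xi)=P_A(\xi\cos\theta)P_B(\xi\sin\theta)$. Let $\mu$ be the image under $\pi_\theta$
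of the natural probability measure on $E_\infty$. It is supported in $[-2,2]$, and
$$
\widehat\mu(\xi)=\prod_{k=1}^\infty P(K^{-k}\xi).
$$
Let $\sigma_n$ be the measure on $\rr$ with density
$$
w_n(\xi)=K^n\prod_{k=0}^{n-1}|P(K^k\xi)|^2
=K^{-n}\Big|\sum_{z\in D_n}e(\xi\,\pi_\theta(z))\Big|^2.
$$
Since $K^n|\widehat\mu(K^n\xi)|^2=|\widehat\mu(\xi)|^2w_n(\xi)$, every Borel set $U$
satisfies
\begin{equation}\label{e-scale}
\int_{K^nU}|\widehat\mu|^2\,d\xi=\int_U|\widehat\mu|^2\,d\sigma_n.
\end{equation}
The quantity that links the two halves of the proof is
$$
\lambda_n=\lambda_n(\theta)=\sigma_n(J),\qquad\text{where }J=[-\tfrac1{12},\tfrac1{12}].
$$
Because $\cos t\geq\frac12$ for $|t|\leq\pi/3$, every finite positive measure $\rho$ on
$[-2,2]$ obeys
\begin{equation}\label{e-cos}
|\widehat\rho(\xi)|\geq\tfrac12\rho(\rr)\qquad\text{for }\xi\in J.
\end{equation}

The following lemma is Salem's trick.

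\begin{lemma}\label{salem}
Let $n\geq0$.
\begin{itemize}
\item[(a)] If $\Gamma$ is a finite union of bounded intervals, then
$\sigma_n(\Gamma-\Gamma)\geq|\Gamma|$.
\item[(b)] At most $48K^n\lambda_n$ pairs $(z,z')\in D_n\times D_n$ satisfy
$|\pi_\theta(z-z')|\leq4$.
\end{itemize}
\end{lemma}

\begin{proof}
Expanding the square in $w_n$, we get
$$
K^{-n}\sum_{z,z'\in D_n}\big|\widehat{\one_\Gamma}(\pi_\theta(z-z'))\big|^2
=\int_\Gamma\int_\Gamma w_n(\xi-\xi')\,d\xi\,d\xi'
\leq|\Gamma|\,\sigma_n(\Gamma-\Gamma).
$$
For (a), keep only the terms with $z=z'$. For (b), take
$\Gamma=[-\frac1{24},\frac1{24}]$. Then $|\Gamma|=\frac1{12}$, $\Gamma-\Gamma=J$, and
$\widehat{\one_\Gamma}(s)\geq\frac1{24}$ for $|s|\leq4$.
\end{proof}


\section{Outline of the proof}\label{sec-outline}

\begin{proposition}\label{prop1}
Let $N\geq1$ and $c_1=(56\sqrt K)^{-1}$. If $|\pi_\theta(E_N)|\geq u>0$, then
$$
\lambda_n(\theta)\leq16/u\qquad\text{for all }0\leq n\leq c_1u\sqrt N.
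$$
\end{proposition}

\begin{proposition}\label{prop2}
There is a constant $b\geq2$ such that, for every integer $m\geq5$, the set
$$
X_m=\{\theta\in[0,\pi]:\ \lambda_n(\theta)\leq2^m/24\ \text{ for all }0\leq n\leq2^{bm}\}
$$
has measure at most $C2^{-m}$.
\end{proposition}

The theorem follows with $p=2b+4$. Let $N$ be large, choose $m$ with
$2^{pm}\leq N<2^{p(m+1)}$, and put $u=384\cdot2^{-m}$. Then $16/u=2^m/24$ and
$$
c_1u\sqrt N\geq384\,c_12^{(b+1)m}\geq2^{bm}.
$$
By Proposition \ref{prop1}, $|\pi_\theta(E_N)|<u$ for all $\theta\notin X_m$. Since
$|\pi_\theta(E_N)|\leq2$ for all $\theta$, Proposition \ref{prop2} gives
$$
\fav(E_N)\leq\pi u+2|X_m|\leq C'2^{-m}\leq2C'N^{-1/p}.
$$
The finitely many remaining values of $N$ are absorbed in the constant.
\qed


\section{Proof of Proposition \ref{prop1}}\label{sec-prop1}

Define an operator on $L^2(\rr)$ by
$$
Tf(x)=\sum_{z\in A\times B}f(Kx-\pi_\theta(z)).
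$$
Then $T^nf(x)=\sum_{z\in D_n}f(K^nx-\pi_\theta(z))$. By rescaling and Plancherel's
theorem,
\begin{equation}\label{e-norm}
\|T^nf\|_2^2=K^{-n}\Big\|\sum_{z\in D_n}f(\,\cdot-\pi_\theta(z))\Big\|_2^2
=\int|\widehat f|^2\,d\sigma_n.
\end{equation}

The sets $S_k=\pi_\theta(E_k)\subset[-2,2]$ decrease, and $|S_0|\leq2$. Hence there is a
$k$ with $0\leq k<N$ and $|S_k\setminus S_{k+1}|\leq2/N$. Put
$$
g=\one_{S_k},\qquad v=|S_k|\geq u,\qquad h=Tg-g.
$$
The function $Tg$ is the sum of the indicator functions of $K$ sets, each of measure
$v/K$, whose union is $S_{k+1}$. Therefore $h$ is supported in $S_k$, and
$$
\int h=0,\qquad|h|\leq K,\qquad h\geq-\one_{S_k\setminus S_{k+1}}.
$$
It follows that $\|h\|_1\leq4/N$, and so $\|h\|_2^2\leq4K/N$.

We now use (\ref{e-norm}) twice. For $f=g$, its last expression and (\ref{e-cos}) give
$$
\|T^ng\|_2\geq\tfrac12v\sqrt{\lambda_n}.
$$
For $f=h$, expand the square in its middle expression. Each term is at most $\|h\|_2^2$,
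and it vanishes unless $|\pi_\theta(z-z')|\leq4$. By Lemma \ref{salem}(b),
$$
\|T^nh\|_2\leq\sqrt{48\lambda_n}\,\|h\|_2\leq14\sqrt{K/N}\,\sqrt{\lambda_n}.
$$

Let $\Lambda$ be the maximum of $\sqrt{\lambda_n}$ over $0\leq n\leq c_1u\sqrt N$, and
let $n$ attain it. Since $T^ng=g+\sum_{j=0}^{n-1}T^jh$, the triangle inequality yields
$$
\tfrac12v\Lambda\leq\sqrt v+14\,n\sqrt{K/N}\,\Lambda\leq\sqrt v+\tfrac14u\Lambda.
$$
As $u\leq v$, we conclude that $\Lambda^2\leq16/v\leq16/u$.
\qed


\section{Proof of Proposition \ref{prop2}}\label{sec-prop2}

Fix $m\geq5$, and put $l=Km$, $U=K^mJ\setminus J$ and
$$
G=G[\theta]=\{\xi\in U:\ \|\xi\cos\theta\|\leq K^{-l}\ \text{ or }\
\|\xi\sin\theta\|\leq K^{-l}\}.
$$
We need two estimates. The first says that $G$ is negligible on average. The second
says that, apart from $G$, the function $\widehat\mu$ is not too small on a large
difference set.

\begin{lemma}\label{lemma-G}
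For all $n\geq l$, we have $\int_0^\pi\sigma_n(G)\,d\theta\leq192\cdot2^{-m}$.
\end{lemma}

\begin{lemma}\label{lemma-Gamma}
There is a positive integer $H$, depending only on $K,A,B$, with the following property.
For each $\theta$ there is a finite union of intervals $\Gamma\subset[0,K^m/12]$ such
that $|\Gamma|\geq2^m/12$ and
$$
|\widehat\mu(\xi)|^2\geq H^{-m}\qquad\text{for all }\xi\in(\Gamma-\Gamma)\setminus(J\cup G).
$$
\end{lemma}

Take these lemmas for granted for the moment. Let $W=(2H)^m$ and $M=l+Wm$. Since
$M\leq2^m(K+2H)^m$, we can fix $b\geq2$, independent of $m$, so that $M\leq2^{bm}$.

Let $\theta\in X_m$ and $n\leq M$. The set $(\Gamma-\Gamma)\setminus J$ lies in $U$, and
by Lemma \ref{salem}(a) its $\sigma_n$-measure is at least
$|\Gamma|-\lambda_n\geq2^m/24\geq1$. Lemma \ref{lemma-Gamma} and (\ref{e-scale}) then give
\begin{equation}\label{e-key}
1\leq\sigma_n(G)+H^m\int_U|\widehat\mu|^2\,d\sigma_n
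=\sigma_n(G)+H^m\int_{K^nU}|\widehat\mu|^2\,d\xi.
\end{equation}
We sum this over $n=l+jm$, $0\leq j<W$. The corresponding sets $K^nU$ are disjoint
subsets of $K^MJ$. By (\ref{e-scale}) and the bound $|\widehat\mu|\leq1$,
$$
H^m\int_{K^MJ}|\widehat\mu|^2\,d\xi\leq H^m\lambda_M\leq W/24.
$$
Hence
$$
\sum_{j=0}^{W-1}\sigma_{l+jm}(G)\geq W/2\qquad\text{for all }\theta\in X_m.
$$
Integrating over $X_m$ and using Lemma \ref{lemma-G}, we get
$|X_m|\leq384\cdot2^{-m}$.
\qed

\begin{proof}[Proof of Lemma \ref{lemma-G}]
We have $w_n(\xi)=R_n(\xi\cos\theta)\,\widetilde R_n(\xi\sin\theta)$, where
$$
R_n=|A|^n|P_{A_n}|^2,\qquad\widetilde R_n=|B|^n|P_{B_n}|^2.
$$
Both functions are $1$-periodic, and by orthogonality both have integral $1$ over a
period. Since $R_n(x)\leq|A|^lR_{n-l}(K^lx)$,
$$
\int_{|x|\leq K^{-l}}R_n(x)\,dx\leq2|A|^lK^{-l}=2|B|^{-l}\leq2^{1-l},
$$
and the bound $2^{1-l}$ holds for $\widetilde R_n$ by symmetry. Now pass to the variables
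$(x,y)=(\xi\cos\theta,\xi\sin\theta)$. The Jacobian $|\xi|$ exceeds $1/12$ on $U$, and
the points with $\xi\in G[\theta]$ are mapped into
$$
Q=\{(x,y)\in[-K^m,K^m]^2:\ \|x\|\leq K^{-l}\ \text{ or }\ \|y\|\leq K^{-l}\}.
$$
Therefore
$$
\int_0^\pi\sigma_n(G)\,d\theta\leq12\iint_QR_n(x)\widetilde R_n(y)\,dx\,dy
\leq12\cdot2\cdot(2K^m)^2\cdot2^{1-l}=192\,(K^22^{-K})^m.
$$
Finally, $K^22^{-K}\leq\frac12$ because $K\geq7$.
\end{proof}


\section{The colouring argument}\label{sec-colour}

\subsection{A colouring of the line}

Fix a positive integer $L$ such that $\|\zeta\|\geq2/L$ for all $\zeta\in Z$. We call a
number $y$ {\em safe} if $\|y-\zeta\|\geq1/L$ for all $\zeta\in Z$.

\begin{lemma}\label{lemma-colour}
The intervals $[j/L,(j+1)/L)$, $j\in\zz$, can be coloured with $4|Z|+1$ colours so that
the difference of any two points of the same colour is safe.
\end{lemma}

\begin{proof}
Join $j,j'\in\zz/L\zz$ by an edge if $\|(j-j')/L-\zeta\|<2/L$ for some $\zeta\in Z$.
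This relation is symmetric since $Z=-Z$, and there are no loops by the choice of $L$.
Each vertex has at most $4|Z|$ neighbours. Colouring the vertices one at a time, we can
therefore give adjacent vertices different colours while using at most $4|Z|+1$ colours.
Give $[j/L,(j+1)/L)$ the colour of $j$ modulo $L$. If two points have the same colour,
their difference is within $1/L$ of $(j-j')/L$ for some non-adjacent $j,j'$, so it is safe.
\end{proof}

\subsection{A lower bound for the product}

\begin{lemma}\label{lemma-product}
There is a constant $c_2>0$ such that, if $K^{-k}y$ is safe for all $0\leq k<m$, then
$$
\prod_{k=1}^m|P_A(K^{-k}y)|\geq c_2^m\,(K^{-m}\|y\|)^K,
$$
and the same holds for $P_B$.
\end{lemma}

\begin{proof}
Let $V=P_{\{0,1,\dots,K-1\}}$, so that
\begin{equation}\label{e-V}
K(1-e(x))V(x)=1-e(Kx),
\end{equation}
and let $\Omega$ be the compact set of all $x\in\rr/\zz$ such that $Kx$ is safe.

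Suppose that $x\in\Omega$ and $P_A(x)=0$. Then $Kx\notin Z$, so $Kx=0$ by the definition
of $Z$. Also $x\neq0$, since $P_A(0)=1$. By (\ref{e-V}), $V(x)=0$. Thus $V$ vanishes at
every zero of $P_A$ in $\Omega$. These zeros have order less than $K$, because $P_A$ is a
polynomial in $e(x)$ of degree less than $K$. So $V^K/P_A$ extends continuously to
$\Omega$ and is bounded there. In other words, for some $c_2>0$,
$$
|P_A(x)|\geq c_2|V(x)|^K\qquad\text{for all }x\in\Omega.
$$
The same reasoning applies to $P_B$.

By assumption, $K^{-k}y\in\Omega$ for $1\leq k\leq m$. It remains to note that
(\ref{e-V}) telescopes to
$$
K^m\big(1-e(K^{-m}y)\big)\prod_{k=1}^mV(K^{-k}y)=1-e(y),
$$
whence $\prod_{k=1}^m|V(K^{-k}y)|\geq K^{-m}|\sin\pi y|\geq K^{-m}\|y\|$.
\end{proof}

\subsection{Proof of Lemma \ref{lemma-Gamma}}

Sort the points $\xi\in[0,K^m/12]$ into classes according to the colours of the $2m$
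numbers
$$
K^{-k}\xi\cos\theta,\qquad K^{-k}\xi\sin\theta,\qquad0\leq k<m.
$$
Each class is a finite union of intervals. By (\ref{e-base}), there are at most
$(4|Z|+1)^{2m}\leq(K/2)^m$ classes, so one of them has measure at least $2^m/12$.
Call it $\Gamma$.

Let $\xi\in(\Gamma-\Gamma)\setminus(J\cup G)$. By Lemma \ref{lemma-colour}, we may apply
Lemma \ref{lemma-product} to both $y=\xi\cos\theta$ and $y=\xi\sin\theta$. In both cases
$\|y\|>K^{-l}$, since $\xi\in U\setminus G$. Moreover $K^{-m}\xi\in J$, so
$|\widehat\mu(K^{-m}\xi)|\geq\frac12$ by (\ref{e-cos}). Hence
$$
|\widehat\mu(\xi)|=|\widehat\mu(K^{-m}\xi)|\prod_{k=1}^m|P(K^{-k}\xi)|
\geq\tfrac12\,c_2^{2m}K^{-2K(m+l)}.
$$
Since $l=Km$, the lemma holds with any integer $H\geq4c_2^{-4}K^{4K(K+1)}$. This
completes the proof of Theorem \ref{main-thm}.
\qed


\section{A remark on the range of $p$}\label{sec-range}

We refer here to the arXiv version of \cite{LZ}. Suppose that
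$|\pi_{\theta_0}(E_\infty)|>0$ and $\tan\theta_0=q/r$ in lowest terms. The range given
there is $p>6+4(1+q+r)/\gamma$, where $\gamma=\log_K\min(|A|,|B|)$. It is derived from
\cite[Lemma 5.1]{LZ}, which in our notation asserts the following. For $0<\epsilon<1$,
the set
$$
Y_\delta=\Big\{y\in[0,K^m]:\ K^m\prod_{k=1}^m|P_A(K^{-k}y)|\leq\delta\Big\}
$$
is covered by the $c\delta^{1-\epsilon}$-neighbourhood of a fixed lattice, together with
$q+r$ intervals of length at most $CK^m\delta^{\epsilon/(q+r)}$.

This fails for
$$
K=25,\qquad A=\{0,2,3,4,6\},\qquad B=\{0,5,10,15,20\}.
$$
Here $A+B$ is a complete residue system modulo $25$, so $A_n+B_n$ consists of $25^n$
distinct integers. Thus $|\pi_{\pi/4}(E_n)|\geq1/\sqrt2$ for all $n$. By compactness the
same holds for $E_\infty$, and we may take $q=r=1$.

On the other hand, $P_A(1/6)=0$ and $K/6\equiv1/6$ modulo $1$. Fix an integer
$d>1/(1-\epsilon)$ and let $m=d+1$. At each of the $25$ points $y=K^d(a+\frac16)$,
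$a=0,\dots,24$, the factors with $1\leq k\leq d$ all vanish. For small $\delta$, the set
$Y_\delta$ therefore contains an interval of length at least $c'\delta^{1/d}$ around each
of these points, with $c'>0$ independent of $\delta$. As $\delta\to0$, the neighbourhood
of the lattice covers none of these $25$ intervals, and the two extra intervals meet at
most two of them.

The error appears to lie in the bound, uniform in $m$, on the degree of the auxiliary
polynomial in \cite[(5.6)]{LZ}. The example does not disprove the numerical range itself,
and we do not know whether that range holds in general.


\end{document}
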